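# Learning Deterministic Parity Acceptors in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A query learner for a regular ω-language may ask whether an ultimately periodic word is in the language, and whether a hypothesis is correct. How much time does it need, as a function of the size of the smallest deterministic acceptor? The published bounds are exponential, already for Büchi acceptors.

We show that quasi-polynomial time suffices for parity acceptors, which recognize all regular ω-languages. The algorithm is deterministic, allows any number of colors, and writes every membership query out in full. For a target with $n$ states it asks $n^{O(\log^3 n)}$ equivalence queries. The quasi-polynomial time bound also holds for proper learning of the deterministic and the fully informative Büchi, coBüchi and parity classes. We do not obtain polynomial time.

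## 1. Introduction

Automata learning builds a finite model of an unknown system from questions about its behavior. For finite words, Angluin's algorithm learns a DFA in polynomial time using *membership queries* and *equivalence queries* [Ang87]. Reactive systems are described by infinite words, and there the corresponding problem has resisted solution for three decades. Maler and Pnueli [MP95] solved it for deterministic weak acceptors. Angluin and Fisman [AF24] close their study of characteristic samples by asking about the fully informative classes. Bohn and Löding [BL21] showed that these are as hard to learn by queries as the full deterministic classes.

Most work beyond weak acceptors changes the representation. There are query learners for a finite-word encoding of the language [FCC+08], for families of DFAs [AF16, LST24, BLLS25], and for strongly unambiguous Büchi automata and multiplicity automata [AAF20, AAFG22]. These representations can be exponentially larger than a deterministic parity acceptor (DPA). Michaliszyn and Otop [MO20] learn DPAs using an additional query that reveals information about the target's runs. Recent canonical forms and passive learners [BL24, LW25, CLW26] do not come with query algorithms. To our knowledge, no published algorithm using only the two standard queries is subexponential in the size of the smallest deterministic Büchi acceptor.

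The main obstacle is that a query $uv^\omega$ reads $v$ many times, from states that the learner can neither choose nor observe. Raising a word to a power forces the run into a cycle. However, nesting such powers once for each color produces exponentially long queries.

Our first result uses *predictors* as hypotheses. A predictor is a program that labels pairs $(u,v)$ representing $uv^\omega$. Throughout, $m$ is the length of the longest counterexample received so far.

**Theorem 1.1.** *There is a deterministic algorithm that learns the language of any $n$-state DPA over $\Sigma$ from membership and equivalence queries. It asks $n^{O(\log^3 n)}$ equivalence queries, with predictors of size $n^{O(\log^3 n)}|\Sigma|$. Its running time is at every point bounded by $\mathrm{poly}(m)\cdot 2^{\mathrm{polylog}(n|\Sigma|)}$.*

Simulating equivalence queries by random examples [Ang88] shows that DPAs are PAC-learnable with membership queries in quasi-polynomial time, under every distribution. The second result is in the query model of [AF24], where hypotheses must belong to the class being learned.

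**Theorem 1.2.** *The classes $\mathbb{DBA},\mathbb{DCA},\mathbb{DPA},\mathbb{IBA},\mathbb{ICA}$ and $\mathbb{IPA}$ are learnable with membership queries and proper equivalence queries in time $\mathrm{poly}(m)\cdot2^{\mathrm{polylog}(n|\Sigma|)}$.*

Several ingredients come from elsewhere. Our chains are modeled on branches of Zielonka trees [Zie98], and their levels on natural colors and layered automata [ES22, CLW26]. Our nested words follow the universal-tree recursion used for parity games [JL17, Par19, CDF+19]. Refining an anchor is in the spirit of homing sequences [RS93] and pointed pairs [LW25]. We use Nisan's generator [Nis92] to avoid randomness.

Section 3 outlines the algorithm, Sections 4–6 describe it, and Section 7 proves Theorem 1.1. Section 8 proves Theorem 1.2, and Section 9 discusses what remains open.

## 2. Preliminaries

**Automata and acceptors.** All automata are deterministic and complete. We write $q\cdot x$ for the state reached from $q$ on $x$, and $\mathcal M(x)$ for the state that $\mathcal M$ reaches from its initial state. A DPA colors its states with natural numbers and accepts a word if the least color seen infinitely often is odd. Büchi and coBüchi acceptors (DBAs and DCAs) are special cases. The classes $\mathbb{IBA},\mathbb{ICA},\mathbb{IPA}$ consist of the DBAs, DCAs and DPAs that are equivalent to an acceptor of the same type on the right congruence automaton of their language.

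The target $L$ is recognized by a DPA $\mathcal P$ with state set $Q$ and initial state $q_\iota$. We assume that a bound $n\ge\max(2,|Q|)$ is known, and remove this assumption in Section 7. At most $n$ colors occur. Logarithms are to base 2.

**Cycles.** For nonempty $x$, let $\mathrm{col}(q,x)$ be the least color of a state entered on the path from $q$ on $x$. A state $p$ is *periodic* for $x$ if $p\cdot x^j=p$ for some $j\ge1$. The least such $j$ is its *period*, and $\pi_p(x)=\mathrm{col}(p,x^j)$. The set of periodic states is $\mathrm{Per}(x)$. The following facts are elementary.

**Proposition 2.1.**

1. $Q\cdot x^n=\mathrm{Per}(x)$, and $\mathrm{col}(q,x^n)\le\pi_{q\cdot x^n}(x)$ for every $q$.
2. If $p=q_\iota\cdot u\in\mathrm{Per}(x)$, then $ux^\omega\in L$ iff $\pi_p(x)$ is odd.
3. The map $p\mapsto p\cdot x$ is a bijection from $\mathrm{Per}(xy)$ to $\mathrm{Per}(yx)$, and $\pi_p(xy)=\pi_{p\cdot x}(yx)$.

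**Queries.** A membership query $(u,v)$, with $v$ nonempty, returns the bit $f(u,v)$ that says whether $uv^\omega\in L$. An equivalence query returns "yes" or an arbitrary pair that the hypothesis labels incorrectly. We use the following form of Angluin's algorithm.

**Proposition 2.2** ([Ang87, RS93]). *Let $\gamma$ map $\Sigma^*$ to a finite set. With an oracle for $\gamma$, one can maintain a Moore machine whose states are access words, each shorter than the number of states, such that:*

1. *the state $x$ outputs $\gamma(x)$, and its $\sigma$-successor outputs $\gamma(x\sigma)$;*
2. *for distinct states $x,x'$ there is an $s$ such that $\gamma(xs)$ and $\gamma(x's)$ have been evaluated and differ.*

*Given a word $w$ on which the machine is wrong, an* update *adds at least one state. The number of evaluations it makes is polynomial in $|\Sigma|$, $\log|w|$ and the number of states. Each evaluated word consists of an access word, at most one letter, and a suffix of a word supplied for an update.*

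**The leading automaton.** We maintain an automaton $\mathcal M$ from an observation table whose tests are ultimately periodic words. Its states $r$ have access words $u_r$ with pairwise different residual languages, so $|\mathcal M|\le n$. A *residual error* is a pair $(u',y)$ with $f(u',y)\ne f(u_r,y)$, where $r=\mathcal M(u')$.

A residual error lets us add a state. Replace longer and longer prefixes of $u'$ by their access words. The answer changes at some step, and this gives a test separating a word $u_{r'}\sigma$ from the access word of its state. Thus there are fewer than $n$ residual errors. After each one we discard everything except the table for $\mathcal M$.

## 3. Learning parity acceptors: an overview

To label a pair $(u_0,v_0)$, compute $r=\mathcal M(u_0v_0^{|\mathcal M|})$ and the least $j\ge1$ such that $v_0^j$ is a loop at $r$. The label is predicted by a learner attached to $r$, on input $v_0^j$. On a counterexample, either $f(u_r,v_0^j)\ne f(u_0,v_0)$, which gives a residual error, or that learner has mispredicted $f(u_r,v_0^j)$.

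We therefore fix $r$ and $u=u_r$, and call $f(y)=f(u,y)$ the *status* of $y$. A *scope* is an automaton $\Phi$, and a *$\Phi$-loop* is a word leading from its initial state back to that state. The first scope is $\mathcal M$ started at $r$. The loops of every later scope are loops of the first. Hence $f(ux,y)\ne f(y)$ is a residual error whenever $x$ is a $\Phi$-loop.

The learner is built from *trackers*. A tracker fixes an *anchor* $z$ and treats words $zyz$ as single letters, called blocks. It assumes that the status of a product of blocks depends only on which blocks occur. While explicit tests support this assumption, the tracker defines a function with a small automaton, which it can learn (Section 4).

The assumption may fail. For example, let $L$ consist of the words over $\{a,b,c\}$ with finitely many factors in $ac^*a$, and let $z=c^n$. The products $(zaz)(zbz)$ and $(zaz)(zaz)(zbz)$ have different statuses, because the acceptor remembers something across the anchor. We call such a pair a *flip*.

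From a flip we compute new anchors whose trackers detect this memory. One of them has a smaller image by a constant factor, so some tracker survives after $O(\log n)$ such steps (Section 5). The survivor distinguishes two states and hands the words that are loops at both to a new learner. Each nested hand-over doubles a lower bound on $|Q|$, so the recursion has depth $O(\log n)$ (Section 6).

## 4. Trackers

Fix a scope $\Phi$. A tracker has:

- an *anchor* $z$, the $n$-th power of a nonempty $\Phi$-loop;
- a finite set $Y$ of *registered* $\Phi$-loops;
- a *chain* $Y\supseteq E_1\supsetneq\dots\supsetneq E_h\ni\varepsilon$, whose last set consists of the *members*.

The *block* of $y\in Y$ is $\hat y=zyz$. A *product* is a nonempty sequence of blocks, identified with its concatenation. Its *content* is the set of $y$ whose blocks occur in it. A *flip* is a pair of products with the same content and different statuses.

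For nonempty $E\subseteq Y$, let $e(E)$ be the product of the blocks of $E$ in shortlex order, and let $\mathrm{st}(E)=f(e(E))$. We require the statuses $\mathrm{st}(E_1),\dots,\mathrm{st}(E_h)$ to alternate.

### 4.1. Maintaining the chain

Say that $E$ *excludes* $y$ if $\mathrm{st}(E\cup\{y\})\ne\mathrm{st}(E)$. Put $E_0=Y$. A pair $(j,y)$ is *open* if $y\in E_{j-1}\setminus E_j$ and $E_j$ does not exclude $y$.

*Saturation* repeats the following while $h\le n$ and an open pair exists. Take an open pair $(j,y)$ with least $j$.

- If some $y'\in E_{j-1}$ is excluded by $E_j$ but not by $E_j\cup\{y\}$, insert the two sets $E_j\cup\{y,y'\}$ and $E_j\cup\{y'\}$ just above $E_j$.
- Otherwise add $y$ to $E_j$.

We saturate when the tracker is created and whenever a word is registered.

**Lemma 4.1.** *Saturation takes polynomially many steps and preserves alternation. A word excluded by some set of the chain remains excluded by some set. If saturation ends with $h\le n$, every registered non-member is so excluded, and no registered word later changes its membership.*

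*Proof.* Each step enlarges a set or lengthens the chain. Alternation is preserved by the choice of $y$ and $y'$.

An insertion leaves the old sets unchanged. Suppose instead that $E_j$ is enlarged and that it excluded $y'$. If $y'\in E_{j-1}$, the enlarged set still excludes $y'$, since otherwise we would have inserted. If not, let $i<j$ be least with $y'\notin E_i$. The pair $(i,y')$ is not open, so $E_i$ excludes $y'$.

When no pair is open, each non-member is excluded by the first set that does not contain it. An excluded word cannot be a member, and the set of members only grows. ∎

### 4.2. Nested words

Let $B$ be a product of blocks of members, called the *core*. For $i\le h$ and $s\ge1$ define

$$U(h+1,s)=B,\qquad U(i,0)=\varepsilon,$$

$$U(i,s)=U(i,\lfloor s/2\rfloor)\;e(E_i)\;U(i+1,s)\;U(i,\lfloor s/2\rfloor).$$

The *nested word* is $U(B)=U(1,n)$. Halving $s$ takes $O(\log n)$ steps and $h\le n+2$, so it consists of $n^{O(\log n)}$ copies of $B$ and of the words $e(E_i)$.

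**Lemma 4.2.** *For every run of $\mathcal P$ on $U(B)$ there are factors $\Lambda_1,\dots,\Lambda_h$, each containing the next and the last containing a copy of $B$, such that $\Lambda_j$ is a product with content $E_j$ on which the run starts and ends in the same state.*

*Proof.* We prove by induction that $\Lambda_i,\dots,\Lambda_h$ exist in any run on $U(i,s)$, $s\ge1$, that takes at most $s$ distinct states at block boundaries. The case $i=h+1$ is trivial.

Otherwise consider the two factors $U(i,\lfloor s/2\rfloor)$, including their endpoints. If they share a state at block boundaries, the factor between these two positions is $\Lambda_i$, and the remaining factors come from $U(i+1,s)$. If not, one of them takes between $1$ and $\lfloor s/2\rfloor$ states, and we apply induction to it. ∎

### 4.3. Audits

Let $x$ be a loop of $\mathcal M$ at $r$. The procedure $\mathbf{Audit}(B,x)$ considers each product $W$ occurring as a factor of $U(B)$, preceded there by a word $x'$. It lets $W^*$ range over $W$ and all products $WW'$, where $W'$ is $W$ with one block replaced by the block of a registered word. With $E$ the content of $W^*$, it compares

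$$f(uxx',W^*),\qquad f(W^*),\qquad \mathrm{st}(E).$$

A difference between the first two gives a residual error. A difference between the last two gives a flip. If there is no difference, the audit *passes*.

**Lemma 4.3.** *Suppose $\mathbf{Audit}(B,x)$ passes. Then $h\le n$, and the run on $U(B)$ from $q_\iota\cdot ux$ has a copy of $B$ with the following property. If a block $\hat y$ of this copy is read from state $q$, and $y'\in Y$ satisfies*

$$q\cdot\hat y'=q\cdot\hat y\quad\text{and}\quad\mathrm{col}(q,\hat y')\ge\mathrm{col}(q,\hat y),$$

*then $y'$ is a member.*

*Proof.* Take the factors and the copy from Lemma 4.2. Since the audit passes, the least color on the loop $\Lambda_j$ has parity $\mathrm{st}(E_j)$. The loops are nested and these parities alternate, so the least colors strictly increase. Hence $h\le n$.

Suppose $y'$ is not a member, and let $E_j$ exclude it. Replace $\hat y$ by $\hat y'$ in $\Lambda_j$, obtaining $\Lambda'_j$. Then $\Lambda_j\Lambda'_j$ is a loop at the same state as $\Lambda_j$, with the same least color. Its content is $E_j\cup\{y'\}$. The audit therefore gives $\mathrm{st}(E_j\cup\{y'\})=\mathrm{st}(E_j)$, a contradiction. ∎

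We use one particular core.

**Lemma 4.4.** *Given $n$ and $k$, one can construct in time $2^{O(\log^2(nk))}$ a word $H$ over $k$ letters with the following property. For every automaton with at most $n$ states, every start state, and every choice of a designated letter for each state, the run on $H$ at some point reads the letter designated for its current state.*

*Proof.* Encode letters by $\lceil\log k\rceil$ bits, so that each has probability at least $1/(2k)$. A random word of length $2k\lceil\ln4n\rceil$ fails from a given state with probability at most $1/(4n)$. Failure is decided by a read-once branching program of width $O(nk)$.

Nisan's polynomial-time generator [Nis92] fools such programs of width $w$ on $t$ bits with error $\eta$, using seeds of length $O(\log t\cdot\log(wt/\eta))$. Take $\eta=1/(4n)$. By a union bound, some seed succeeds from all start states. Let $H$ concatenate the words for all seeds. ∎

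The *standard audit* is $\mathbf{Audit}(H,\varepsilon)$, where the letters of $H$ are the blocks of the members. Call a state $q$ *faithful* if any two registered words whose blocks have the same end state and the same least color from $q$ are both members or both non-members.

**Lemma 4.5.** *If the standard audit passes, some state is faithful.*

*Proof.* Otherwise, designate for each state the block of the member in an offending pair. Every copy of $H$ reads a designated block in its state, contradicting Lemma 4.3. ∎

Every saturation is followed by the standard audit. If any audit finds a flip, the tracker *dies* and its current activity is abandoned.

For the analysis, fix a *witness* of the tracker: a state that is faithful at the last standard audit it ever passes. Memberships never change, so the witness is also faithful at all earlier audits.

### 4.4. The machine of a tracker

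Let $g(y)=1$ if $y$ is a $\Phi$-loop and a member, and $g(y)=0$ otherwise. Evaluating $g$ on a new $\Phi$-loop registers it. The tracker applies Proposition 2.2 to the function $y\mapsto(\Phi(y),g(y))$. Its *machine* $\mathcal A$ is the minimized result. The state $\mathcal A(y)$ determines $\Phi(y)$, and we say that it lies *over* $\Phi(y)$.

For $\Phi$-loops $x,x'$, the procedure $\mathbf{Compare}(x,x')$ does nothing if $\mathcal A(x)=\mathcal A(x')$. Otherwise it takes a shortest $s$ distinguishing these states, and evaluates $g(xs)$ and $g(x's)$. If the machine is wrong on either word, it is updated. If not, $g(xs)\ne g(x's)$, and $s$ is a *separator*.

**Lemma 4.6.** *Let $q$ be the witness of a tracker.*

1. *While the tracker lives, its machine has at most $n^2$ states over each state of $\Phi$. It is updated at most $n^2|\Phi|$ times.*
2. *Let $x,y$ be $\Phi$-loops. Suppose $p=q\cdot zx$ is periodic for $y$ with period dividing $j$, and $\mathrm{col}(q,zx)\le\pi_p(y)$. If $\mathbf{Compare}(xy^j,x)$ causes no update, death or residual error, then $\mathcal A(xy^j)=\mathcal A(x)$.*

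*Proof.* Suppose two words $x,x'$ have the same $\Phi$-state and the same pair $(q\cdot zx,\mathrm{col}(q,zx))$. By faithfulness, $g(xs)=g(x's)$ whenever both have been evaluated. There are at most $n^2$ such pairs, so (1) follows from Proposition 2.2. In (2), the words $xy^j$ and $x$ have the same pair, so they have no separator. ∎

## 5. From a flip to a lighter anchor

Suppose a tracker with anchor $z$ dies with a flip $W_0,W_1$ of content $S$, where $f(W_\sigma)=\sigma$. Powers of one block have the same status, so $|S|\ge2$.

In this section products use only blocks from $S$. They all end with $z$, so their periodic states lie in $Q\cdot z$. A *rotation* of a product is a cyclic shift by whole blocks.

For products $y,y'$, write $y\prec y'$ if $f(y)\ne f(y')$ and there are $i,j\in[1..n]$ such that

$$f\big(y^{ii'}\,y'^{\,jj'}\big)=f(y)\qquad\text{for all }i',j'\in[1..n].$$

This relation is decided by membership queries. We will see that it compares colors at a common periodic state.

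### 5.1. Closing a word

Given products $X_1b_1$ and $X_2b_2$, put $\alpha=b_1X_1$ and $\beta=X_2b_2$. The *$(i,j)$-join* of $b_1$ and $b_2$ is

$$b=b_2\,\beta^{j-1}\alpha^{i-1}b_1.$$

Thus $X_1X_2b$ is a rotation of $\alpha^i\beta^j$.

The procedure $\mathbf{Close}(X,W,T)$ takes a product $X$, a test $T$, and a product $W$ of content $S$ that passes $T$. It seeks a *closer*: a product $b$ such that $Xb$ has content $S$ and both $Xb$ and $bX$ pass $T$.

- If $X$ is one block, write $W=W'XW''$ and propose $b=W''W'$.
- Otherwise cut the sequence of blocks into halves, $X=X_1X_2$, and recursively find closers $b_1,b_2$. Find $i,j\le n$ such that $\alpha^i\beta^j$ passes $T$, and propose the $(i,j)$-join. If no such $i,j$ exist, the whole procedure *stops at the pair* $\alpha,\beta$.

If $Xb$ or $bX$ fails $T$ for a proposed $b$, the whole procedure *stops at a rotation*. It has then found products $x,x'$ such that $x'x$ passes $T$ and $xx'$ fails.

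### 5.2. The children of a dead tracker

**Step 1.** Start a list $\mathcal C$ with $W_0,W_1$. If one of these is $\prec$ the other, name them $a\prec W$ and run $\mathbf{Close}(a^n,W,T)$, where $y$ passes $T$ iff $a\prec y$.

If this stops at a pair, add both words to $\mathcal C$. If it stops at a rotation, with products $x,x'$, define sets $\mathcal K_j$ for $j\le n+1$ as follows. An element $b$ of $\mathcal K_j$ is regarded as closing the word $x^j$.

- $\mathcal K_1=\{x'\}$.
- $\mathcal K_{2e}$ consists of all joins of an element of $\mathcal K_e$ with itself.
- $\mathcal K_{2e+1}$ consists of all joins of an element of $\mathcal K_{2e}$ with $x'$.

All exponents in these joins range over $[1..n]$. For every $b\in\mathcal K_j$ and $i,i'\le n$, add to $\mathcal C$ the words

$$x^jb,\qquad bx^j,\qquad x^ja^{i'}(bx^j)^{i-1}b.$$

**Step 2.** For each $y\in\mathcal C$ and $\sigma\in\{0,1\}$, run $\mathbf{Close}(y^n,W_\sigma,T)$, where $T$ tests for status $\sigma$. If it finds a closer $b$, put $by^n$ in a list $\mathcal O_\sigma$. If it stops at a pair, put both words in $\mathcal O_\sigma$.

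**Step 3.** For each $w\in\mathcal O_\sigma$ and $w'\in\mathcal O_{1-\sigma}$, form a tracker with scope $\Phi$, anchor $w^n$ and initial chain

$$Y=\{\varepsilon,w'^{\,4n}\}\supsetneq\{\varepsilon\}.$$

Keep it if the two sets have different statuses. The trackers kept are the *children*.

The set $\mathcal K_j$ is reached in $O(\log n)$ steps, each multiplying the size by at most $n^2$. There are therefore $n^{O(\log n)}$ children, whatever the length of the flip.

### 5.3. Lineages and validation

A *lineage* consists of an initial tracker, of generation $0$, and its descendants. Let $\Delta=4\lceil\log n\rceil$. Children are created only when a tracker of generation less than $\Delta$ dies. Thus a lineage contains $n^{O(\log^2n)}$ trackers.

If a lineage has no live tracker left, we *validate* it. Let $\mathcal W$ contain all products that were listed in Steps 1–2, or given to a test $T$, anywhere in the lineage, together with their rotations.

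- A *move* is a prefix of $y^{4n}$ ending at a block boundary, for $y\in\mathcal W$.
- A *trial* is a nonempty word $y^iy'^{\,j}$ with $y,y'\in\mathcal W$ and $0\le i,j\le4n^2$.

Validation checks that $f(ux,y)=f(y)$ for every trial $y$ and every concatenation $x$ of at most $\Delta+1$ moves.

**Theorem 5.1.** *If a lineage has no live tracker, its validation finds a residual error.*

For the rest of this section, suppose that validation finds none. Let $R_k$ be the set of states $q_\iota\cdot ux$, where $x$ is a concatenation of at most $k$ moves. We use three consequences of this supposition.

- **(V1)** A word of $\mathcal W$ has the same status as its rotations.
- **(V2)** If $y$ is a trial and $p\in\mathrm{Per}(y)\cap R_{\Delta+1}$, then $f(y)$ is the parity of $\pi_p(y)$.
- **(V3)** If $y,y'\in\mathcal W$ have different statuses and a common periodic state $p\in R_{\Delta+1}$, then $y\prec y'$ iff $\pi_p(y)<\pi_p(y')$.

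For (V1), note that $f(xx')=f(ux,x'x)$. Property (V2) is Proposition 2.1(2). For (V3), let $i,j\le n^2$ be multiples of the two periods of $p$. Then $y^iy'^{\,j}$ is a loop at $p$ with least color $\min(\pi_p(y),\pi_p(y'))$, and (V2) applies. In the definition of $\prec$, take the periods as $i,j$ for one implication and as $i',j'$ for the other.

Fix a dead tracker of generation less than $\Delta$, with anchor $z$, and fix $1\le k\le\Delta$. Put

$$I=(Q\cdot z)\cap R_{k+1},\qquad N=|I|.$$

A product $y$ is *heavy* if $|\mathrm{Per}(y)\cap R_k|>5N/6$, and *light* otherwise. For a heavy $y$, fewer than $N/6$ states of $I$ lie outside $\mathrm{Per}(y)\cap R_k$. In particular, any six heavy products have a common periodic state in $R_k$.

**Lemma 5.2.** *Some word in $\mathcal C$ is light.*

*Proof.* Suppose all are heavy. Then $W_0,W_1$ have a common periodic state, so by (V3) Step 1 runs $\mathbf{Close}$.

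*The procedure stops at a rotation.* Suppose it finds a closer $b$, and put $y=ba^n$. The state $p=q_\iota\cdot uy^n$ lies in $R_1$ and is periodic for both $y$ and $a$. Proposition 2.1(1) gives $\pi_p(y)\le\pi_p(a)$, contradicting $a\prec y$.

Suppose it stops at a pair $\alpha,\beta$. Take a common periodic state $p\in R_k$ of $\alpha,\beta,a$, with periods $i,j$ for $\alpha,\beta$. Then $\alpha^i\beta^j$ is a loop at $p$ whose least color exceeds $\pi_p(a)$ and has the opposite parity. So $a\prec\alpha^i\beta^j$, again a contradiction.

We thus have $a\prec x'x$ but not $a\prec xx'$. By (V1), (V3) and heaviness, $xx'\prec a$.

*Good closers exist.* Call $b\in\mathcal K_j$ *good* if

$$x^jb\prec a,\qquad xbx^{j-1}\prec a,\qquad a\prec bx^j.$$

The word $x'$ is good. We show that good $b\in\mathcal K_e$ and $b'\in\mathcal K_{e'}$, joined as in Step 1, have a good join.

Put $\alpha=bx^e$ and $\beta=x^{e'}b'$. For $p\in\mathrm{Per}(\alpha)$, let $p^-$ be the state of $\mathrm{Per}(x^eb)$ with $p^-\cdot x^e=p$. Choose $p\in\mathrm{Per}(\alpha)\cap\mathrm{Per}(\beta)\cap R_k$ such that the four states

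$$p^-,\qquad p,\qquad p\cdot x^{e'-1},\qquad p\cdot x^{e'}$$

are periodic for $a$. Each of these four states depends injectively on $p$, ends a product or equals $p$, and is at most one move from $p$. So each lies in $I$. Each of the six requirements therefore rules out fewer than $N/6$ states, and $p$ exists.

Let $b''$ be the join whose exponents are the periods of $p$ for $\alpha$ and $\beta$. By goodness,

$$\pi_p(\beta)<\pi_p(a)<\pi_p(\alpha).$$

Hence $x^{e+e'}b''$ is a loop at $p^-$ with least color $\theta=\pi_p(\beta)$. Its rotations $xb''x^{e+e'-1}$ and $b''x^{e+e'}$ are loops at $p\cdot x^{e'-1}$ and $p\cdot x^{e'}$, with the same least color. At $p^-$ we have

$$\theta<\pi_p(\alpha)=\pi_{p^-}(x^eb)<\pi_{p^-}(a).$$

At the other two states, the corresponding rotations of $\beta$ have color $\theta$. Goodness of $b'$ then gives

$$\pi_{p\cdot x^{e'}}(a)<\theta<\pi_{p\cdot x^{e'-1}}(a).$$

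By (V2) and (V3), $b''$ is good. Thus there is a good $b_j\in\mathcal K_j$ for every $j\le n+1$. Put $C_j=x^jb_j$.

*There is a long alternating sequence.* Fix $j\le n$ and put $\alpha=b_jx^j$. As above, choose $p\in\mathrm{Per}(\alpha)\cap\mathrm{Per}(a)\cap R_k$ with $p^-\in\mathrm{Per}(C_{j+1})$. Let $i,i'$ be its periods for $\alpha,a$. The word

$$D_j=x^ja^{i'}\alpha^{i-1}b_j\in\mathcal C$$

is a loop at $p^-$ with least color $\pi_p(a)$. Moreover,

$$\pi_{p^-}(C_{j+1})=\pi_p(xb_{j+1}x^j)<\pi_p(a)<\pi_p(\alpha)=\pi_{p^-}(C_j).$$

So $C_{j+1}\prec D_j\prec C_j$.

Write $y_1,\dots,y_{2n}$ for $C_1,D_1,\dots,C_n,D_n$. We claim that $y_t\prec y_s$ whenever $t-s$ is positive and odd. For $t-s\ge3$, induction gives $y_t\prec y_{t-1}\prec y_{t-2}\prec y_s$. These four heavy words have a common periodic state, where (V3) proves the claim.

Each pair $C_j,D_j$ has more than $2N/3$ common periodic states in $I$. Some $p\in I$ is therefore periodic for both words of more than $2n/3$ pairs. By the claim and (V3), the colors $\pi_p$ of these words strictly decrease along the sequence. This gives more than $n$ colors, a contradiction. ∎

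**Lemma 5.3.** *Some child has an anchor $z'$ with $|(Q\cdot z')\cap R_k|\le5N/6$.*

*Proof.* Let $y\in\mathcal C$ be light, and consider the call $\mathbf{Close}(y^n,W_\sigma,T)$ in Step 2. By (V1), it does not stop at a rotation.

If it finds a closer $b$, then $\mathrm{Per}(by^n)\subseteq\mathrm{Per}(y)$, so $by^n$ is light. Suppose it stops at a pair $\alpha,\beta$. At a common periodic state in $I$, the two periods would give a product $\alpha^i\beta^j$ of status $\sigma$. Hence there is no such state, and one of $\alpha,\beta$ is light.

We thus have light words $w\in\mathcal O_0$ and $w'\in\mathcal O_1$. In the two trackers formed from them, the upper sets have the statuses of $w^{3n}w'^{\,4n}w^n$ and $w'^{\,3n}w^{4n}w'^{\,n}$. By validation, both equal $f(w^{4n}w'^{\,4n})$. The lower sets have statuses $0$ and $1$, so one of the two trackers is kept. Proposition 2.1(1) gives the bound for its anchor. ∎

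*Proof of Theorem 5.1.* Starting from generation $0$, apply Lemma 5.3 with $k=\Delta,\Delta-1,\dots,1$. We reach an anchor $z'$ with

$$|(Q\cdot z')\cap R_1|\le(5/6)^\Delta n<1.$$

But this set contains $q_\iota\cdot uz'$. ∎

## 6. The learning algorithm

Trackers of generation $0$ are called *frames*, and all others are called *filters*.

### 6.1. Filters

Consider a filter formed from $w,w'$. Since $\{\varepsilon\}$ initially excludes $w'^{\,4n}$, we have $g(\varepsilon)=1$ and $g(w'^{\,4n})=0$.

At creation and after every update, the filter performs the following *repair*, starting again whenever an update occurs.

1. Update $\mathcal A$ if it is wrong on $w'^{\,4n}$.
2. Run $\mathbf{Compare}(w^j,\varepsilon)$ for all $j\le n$.
3. If words $c,s_c$ have not yet been chosen, take a prefix $c'$ of $w$ that consists of whole blocks of the parent and satisfies $\mathcal A(c')\ne\mathcal A(\varepsilon)$. Run $\mathbf{Compare}(c',\varepsilon)$. If this yields a separator, fix it permanently as $s_c$, and fix $c=c'$.
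4. Update $\mathcal A$ if it is wrong on $cs_c$ or $s_c$.

**Lemma 6.1.** *If the filter survives the repair, then $c$ and $s_c$ are defined, $g(cs_c)\ne g(s_c)$, and the machine is correct on both words. Moreover, $\mathcal A(\varepsilon)$ is reachable from $\mathcal A(c)$.*

*Proof.* The repair ends by Lemma 4.6(1). After step 1, the word $w'^{\,4n}$ is not a loop at $\mathcal A(\varepsilon)$, so some block of the parent from $S$ is not a loop there. That block occurs in $w$, which has content $S$. The prefix just before it or the prefix just after it can serve as $c'$.

For the witness $q$, the state $q\cdot w^n$ is periodic for $w$. Proposition 2.1(1) and Lemma 4.6(2) give $\mathcal A(w^j)=\mathcal A(\varepsilon)$ for some $j\le n$. Since $c$ is a prefix of $w$, the last assertion follows. ∎

The *subscope* $\Phi'$ of the filter is the reachable product of two copies of $\mathcal A$, started at $\mathcal A(\varepsilon)$ and $\mathcal A(c)$. Both components always lie over the same state of $\Phi$. Thus $|\Phi'|\le n^4|\Phi|$, and every $\Phi'$-loop is a $\Phi$-loop. The filter *captures* $v$ if $v^j$ is a $\Phi'$-loop for some $j\le n^2$.

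### 6.2. The learner for a scope

Let $K=\lfloor\log n\rfloor+1$. A learner has a scope $\Phi$, a *depth* $t\le K$, and an initially empty collection of lineages. The learner attached to $r$ has depth $1$. If $t<K$, each live filter owns a *sublearner* of depth $t+1$ for its subscope. The sublearner is replaced by a fresh one whenever the filter is updated, and discarded when the filter dies.

Each frame has a *seed* and a positive integer *level*. The status of its last set is the status of its seed, and equals its level modulo $2$. A frame *contains* $v$ if $\mathcal A(v^j)=\mathcal A(\varepsilon)$ for some $j\le n$. Let $\ell(v)$ be the largest level of a live frame containing $v$, or $0$ if there is none.

**Prediction.** Let $v$ be a nonempty $\Phi$-loop. If a live filter captures $v$, take the oldest such filter and the least suitable $j$. Predict as its sublearner does on $v^j$, or predict $0$ if $t=K$. If no live filter captures $v$, predict $\ell(v)\bmod2$.

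**Processing a mistake on $v$.** An *event* is an update, a death, or the creation of a frame.

If $v$ is captured and $t<K$, pass $v^j$ to the sublearner. If $v$ is captured and $t=K$, run the depth test of Section 6.3. Otherwise perform the following steps. Stop at the first event, once the resulting repairs, children and validations have been dealt with.

- **(M1)** For every live tracker and every $j\le n^2$, run $\mathbf{Compare}(v^j,\varepsilon)$. For filters, also run $\mathbf{Compare}(cv^j,c)$.
- **(M2)** If $\ell(v)=0$, create a frame with seed $v$, level $1$, anchor $v^n$ and chain $\{\varepsilon\}$.
- **(M3)** Otherwise take a frame $F$ of level $\ell(v)$ and $j\le n$ with $\mathcal A(v^j)=\mathcal A(\varepsilon)$. Put $z'=v^{nj}$. Evaluate the function $g$ of $F$ on $z'^2$ and $z'^4$, and update $F$ if either value is $0$. If both are members, let $z$ and $E_1,\dots,E_h$ be the anchor and chain of $F$, and put

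$$E'_i=\{\varepsilon\}\cup\{z\hat yz:y\in E_i\},$$

  where $\hat y$ is the block in $F$. Create a frame with seed $v$, level $\ell(v)+1$, anchor $z'$ and chain $Y=E'_1\supsetneq\dots\supsetneq E'_h\supsetneq\{\varepsilon\}$.

Before creating this last frame we must check alternation. With the new anchor, the word $e(E'_i)$ is a cyclic shift, by a $\Phi$-loop, of

$$(zz'^4z)\,\hat y_1\,(zz'^2z)\,\hat y_2\cdots(zz'^2z)\,\hat y_d,$$

where $y_1,\dots,y_d$ enumerate $E_i$. The displayed word is a product for $F$ with content $E_i$. If $\mathrm{st}(E'_i)\ne\mathrm{st}(E_i)$, querying this word gives a residual error or a flip for $F$, and we act on that instead. Otherwise the new chain alternates, because its last set has status $f(v)\ne\ell(v)\bmod2$.

By induction, the chain of a frame is at least as long as its level. A frame that passes an audit therefore has level at most $n$.

### 6.3. The depth test

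Suppose a word has been passed through filters $F_1,\dots,F_K$, with scopes $\Phi_1,\dots,\Phi_K$. Let $\Phi_{K+1}$ be the subscope of $F_K$. We construct words $U_t$ with *marked positions*, starting from $U_{K+1}=\varepsilon$ with its single position marked.

For $t=K,\dots,1$, work in the filter $F_t$. Order $\{\varepsilon,c\}$ as $c_0,c_1$ so that $g(c_0s_c)=0$ and $g(c_1s_c)=1$. By Lemma 6.1, there is a shortest word $d$ leading from $\mathcal A(c_0)$ to $\mathcal A(c_1)$. Put

$$y_t=c_0\,U_{t+1}\,d\,U_{t+1}\,s_c.$$

A *shortcut* is obtained by deleting the factor between a marked position in the first $U_{t+1}$ and a marked position in the second.

Evaluate $g$ on $y_t$ and on all shortcuts. If the machine is wrong on one of them, update it and stop. Otherwise let $U_t$ be the nested word of $F_t$ with core $\hat y_t$. Its marked positions are those of the two copies of $U_{t+1}$ in each copy of the core.

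Finally, for every $t$ and every copy of $U_t$ in the construction of $U_1$, preceded by a word $x$, run $\mathbf{Audit}(\hat y_t,x)$ for $F_t$.

**Lemma 6.2.** *The depth test causes an event or finds a residual error.*

*Proof.* Suppose it does neither. By downward induction, each marked position cuts $U_t$ into two $\Phi_t$-loops. Indeed, $z,c_0,d,s_c$ and all blocks of $F_t$ are $\Phi_t$-loops, as are all $\Phi_{t+1}$-loops. In particular, the words $x$ in the final audits are loops of $\mathcal M$ at $r$.

A $\Phi_{t+1}$-loop fixes both $\mathcal A(c_0)$ and $\mathcal A(c_1)$. The machine of $F_t$ thus outputs $1$ on $y_t$ and $0$ on every shortcut. No update occurred, so $y_t$ is a member and no shortcut is.

Consider the run on $U_1$ from $q_\iota\cdot u$. We show that it takes at least $2^{K+1-t}$ distinct states at the marked positions of each copy of $U_t$. This is clear for $t=K+1$.

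For $t\le K$, take the copy of the core given by Lemma 4.3. If its two copies of $U_{t+1}$ shared a state at marked positions, the corresponding shortcut would delete a loop of the run. Its block would have the same end state as $\hat y_t$ and no smaller least color. Lemma 4.3 would make it a member. Hence the two sets of states are disjoint, and the induction step follows.

For $t=1$ we obtain $2^K>n$ states, a contradiction. ∎

## 7. Correctness and running time

Every mistake causes an event or a residual error. It remains to bound the events and their cost.

**Lemma 7.1.** *Each learner creates at most $n^{O(\log n)}$ frames.*

*Proof.* Consider a tracker with anchor $z$ and witness $q$, in a lineage with seed $v$. Put $p=q\cdot z$. A frame of level $\ell$ has *type* $(\ell,p,\pi_p(v))$. A filter for which $c$ is defined has type $(p,\pi_p(v),p',\pi_{p'}(v))$, where $p'=p\cdot c$.

The words $z$ and $c$ end with $v^n$. By Proposition 2.1(1), these states are periodic for $v$, and

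$$\mathrm{col}(q,z)\le\pi_p(v),\qquad\mathrm{col}(q,zc)\le\pi_{p'}(v).$$

There are at most $2n^4$ types.

Suppose a tracker of type $\tau$ is alive when a frame with seed $v'$ is created. We claim that no tracker in the new lineage ever has type $\tau$. Otherwise the states in $\tau$ are periodic for $v'$, with the colors recorded in $\tau$. Let $j\le n^2$ be the product of their periods. Step (M1) for $v'$ caused no event, so Lemma 4.6(2) applies to its comparisons.

- If $\tau$ is the type of a filter, that filter captured $v'$, so no frame would have been created.
- If $\tau$ is the type of a frame, that frame contained $v'$, so the new frame has a greater level and hence a different type.

This proves the claim.

When the learner creates its last frame, every earlier lineage has a live tracker, by Theorem 5.1. For each such lineage choose a branch leading to a live tracker, and record the set of types on that branch. Whenever a later frame is created, one tracker on the branch is alive and has a type. By the claim, different lineages receive different sets. Each set has at most $\Delta+1$ elements, so there are $n^{O(\log n)}$ lineages. ∎

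*Proof of Theorem 1.1.*

**Equivalence queries.** A scope at depth $t$ has at most $n^{4t-3}=n^{O(\log n)}$ states. By Lemma 7.1 and the bound on lineages, a learner creates $n^{O(\log^2n)}$ trackers. Each is updated $n^{O(\log n)}$ times, and each filter receives at most one sublearner at its creation and one per update.

Let $N_t$ bound the events in a learner of depth $t$ and its sublearners. Then

$$N_t\le n^{O(\log^2n)}(1+N_{t+1}),\qquad N_{K+1}=0.$$

Hence $N_1=n^{O(\log^3n)}$. There are at most $n$ learners of depth $1$ and fewer than $n$ restarts. So after $n^{O(\log^3n)}$ counterexamples the predictor is correct. It consists of $\mathcal M$ and the machines of the live trackers, which gives the size bound.

**Running time.** At a given moment, let $\nu$ be the largest number of registered words in a tracker so far, and $\mu$ the greatest length of a block. We may assume $m,\mu\ge4$.

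The depth test has $n^{O(\log^2n)}$ marked positions. Each mistake or update therefore registers at most $n^{O(\log^2n)}\mathrm{poly}(|\Sigma|,\log\mu)$ words in a tracker. A frame also inherits words through at most $n$ earlier frames. Consequently,

$$\log\nu\le\mathrm{polylog}(n|\Sigma|)+O(\log\log\mu).\tag{1}$$

Put $\Gamma=2^{\mathrm{polylog}(n\nu)}$, for a sufficiently large polynomial. Every product built by a tracker has at most $\Gamma$ blocks. For audits this follows from Section 4.2 and Lemma 4.4. A join multiplies the number of blocks by at most $2n$, and both $\mathbf{Close}$ and the sets $\mathcal K_j$ nest joins to logarithmic depth. The number of queries in an audit, in a computation of children, or in a validation is also at most $\Gamma$.

An input to a learner has length at most $mn^{2K}$. A block of a frame has length at most $\Gamma m$, since each inheritance adds only a bounded number of anchors. A block of a filter is at most $\Gamma$ times as long as the longest input, block of its parent, or block of a sublearner. These dependencies have depth $O(K\Delta)$, so

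$$\log\mu\le\log m+\mathrm{polylog}(n\nu).\tag{2}$$

Together, (1) and (2) give $\log\nu\le\mathrm{polylog}(n|\Sigma|)+O(\log\log m)$. For every constant $a$ we have $2^{(\log\log m)^a}=O(m)$. Thus both $\Gamma$ and $\mu$ are at most $\mathrm{poly}(m)\cdot2^{\mathrm{polylog}(n|\Sigma|)}$. The total time is polynomial in these quantities and the number of events.

**Unknown size.** Run the algorithm with $n=2,4,8,\dots$. Abandon a run when a step fails to have its proved outcome or a proved bound is exceeded. The first value that is at least $|Q|$ succeeds. ∎

## 8. Proper equivalence queries

We replace a predictor by an acceptor that imitates it on short examples. Agreement on short lassos is studied, under an additional language-inclusion requirement, in [DFT19].

**Lemma 8.1.** *Given one of our predictors and an integer $\lambda$, one can construct a deterministic weak acceptor $\mathcal B$ in time $\mathrm{poly}(\lambda,|\Sigma|)\,n^{O(\log^3n)}$, with the following property. For every pair $(u_0,v_0)$ with $|u_0|,|v_0|\le\lambda$, one can efficiently find a pair $(u',v')$ of length $\mathrm{poly}(\lambda)$ that represents the same word, and whose predicted label is the answer of $\mathcal B$ on that word.*

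*Proof.* Choose a prime $P$ with $\lambda<P\le2\lambda$. The acceptor runs $\mathcal M$ on its input, and after $\lambda$ letters it tests $p=1,\dots,\lambda$ in turn as periods.

A test starting at position $t$ compares the letters at $t+iP$ and $t+iP+p$, for $0\le i<\lambda$. It stores only one letter and some counters. The positions $t+iP$ cover all residues modulo $|v_0|$, so the test is exact, and some $p$ passes.

At the first success, let $u'$ be the input read so far and $v'$ the next $p$ letters. The remaining input is $v'^{\,\omega}$. The acceptor evaluates the predictor by successive passes over powers of $v'$. It stores its place in the prediction procedure, the current machine state, and counters for exponents of size $n^{O(\log n)}$. It then enters an accepting or a rejecting sink. Only the accepting sink accepts. ∎

*Proof of Theorem 1.2.* The acceptor $\mathcal B$ can be given a Büchi, coBüchi or parity condition. Its language is fully informative, as is that of every deterministic weak acceptor [AF24]. So it is a proper hypothesis in all six classes.

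Simulate the algorithm of Theorem 1.1, starting with $\lambda=1$, and submit $\mathcal B$ in place of each predictor. If both parts of the counterexample have length at most $\lambda$, return the pair $(u',v')$ of Lemma 8.1 to the simulation.

Otherwise increase $\lambda$ to the maximum of $2\lambda$ and the counterexample's length, so that $\lambda\le2m$. Before retrying, submit the first $\lambda$ acceptors of the required type, in order of size. For a fully informative class, skip those outside the class, using the polynomial-time tests of [AF24].

With colors taken from $[0..n]$, there are $2^{O(n|\Sigma|\log n)}$ acceptors with at most $n$ states. Learning thus ends after $O(n|\Sigma|\log n)$ increases of $\lambda$, if not earlier. The time bound follows. ∎

This conversion may cause the teacher to return long counterexamples, whose length the standard definition allows in the time bound. Theorem 1.1 does not rely on this feature: its number of hypotheses and their size are independent of $m$.

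## 9. Discussion

We have shown that every regular ω-language is learnable from the two standard queries in time quasi-polynomial in the size of its smallest DPA. This gives a quasi-polynomial answer to the query-learning question of [AF24] for the Büchi, coBüchi and parity classes.

Whether polynomial time suffices for DPAs remains open. Superpolynomial factors enter through the nested words, the generator, the joins, the lineages and the recursion on scopes. We have not tried to optimize the exponent.

A Rabin or Streett acceptor with $n$ states and $k$ pairs has an equivalent DPA with $n\cdot2^{O(k\log k)}$ states [GTW02]. Theorem 1.1 therefore remains quasi-polynomial for these acceptors when $k$ is polylogarithmic in $n$. Our argument does not cover general Rabin, Streett or Muller acceptors. It uses the fact that the status of a union of two loops is decided by the smaller of their least colors.
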